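\documentclass[10pt, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Mor}{\operatorname{Mor}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Mass-critical hyperbolic NLS]{The mass-critical hyperbolic nonlinear Schr\"odinger equation in three and higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

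\begin{abstract}
We study the equation $(i\partial_t+\Delta_y-\Delta_z)u=|u|^{4/d}u$ on $\R^k_y\times\R^l_z$, where $d=k+l\geq3$. Its energy has no sign. For $k>l$ we prove that all data in $L^2$ lead to global solutions that scatter. For $1\leq k\leq l$ we prove the same for data that are radial in $z$. The proof uses a long-time Strichartz estimate and a frequency-localized Morawetz inequality in a single spatial direction, which is selected by the multiplicative ergodic theorem. We also prove an inverse Strichartz theorem for every signature.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the Cauchy problem for the hyperbolic (or non-elliptic) nonlinear Schr\"odinger equation
\begin{equation}\label{nls}
(i\partial_t+\Box)u=|u|^{p}u,\qquad u(0)=u_0,\qquad \Box:=\Delta_y-\Delta_z.
\end{equation}
Here $x=(y,z)\in\R^k\times\R^l$ with $k,l\geq1$ and $d=k+l\geq3$. Throughout,
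$$p=\tfrac4d,\qquad q=p+2,\qquad F(u)=|u|^pu,\qquad U(t)=e^{it\Box}.$$
Complex conjugation changes the sign of the nonlinearity and exchanges $k$ with $l$, so \eqref{nls} covers both signs. The rescaling $u\mapsto\lambda^{d/2}u(\lambda^2t,\lambda x)$ preserves both the equation and the conserved \emph{mass} $M(u)=\norm{u(t)}_2^2$. The problem is therefore \emph{mass-critical}.

\begin{definition}[Solution]
A \emph{solution} on an interval $I$ is a function in $C_tL^2_x\cap L^q_{t,x}$, locally in time, that satisfies \eqref{nls} in Duhamel form. It is \emph{maximal} if it has no extension to a larger interval, and \emph{global} if $I=\R$.
\end{definition}

\begin{definition}[Scattering size]
We set $S_I(u):=\iint_{I\times\R^d}|u|^q\,dx\,dt$. A global solution \emph{scatters} if $U(-t)u(t)$ converges in $L^2$ as $t\to\pm\infty$.
\end{definition}

We prove the following.

\begin{theorem}\label{thm:main}
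Let $d\geq 3$ and $u_0\in L^2(\R^d)$. Assume that either
\begin{itemize}
\item[(a)] $k>l$, or
\item[(b)] $k\leq l$ and $u_0$ is radial in $z$.
\end{itemize}
Then the maximal solution to \eqref{nls} is global and scatters. Moreover, $S_\R(u)\leq C(M(u_0))$ for a function $C:[0,\infty)\to[0,\infty)$.
\end{theorem}

For example, consider $(i\partial_t+\partial_1^2+\partial_2^2-\partial_3^2)u=\pm|u|^{4/3}u$ on $\R^3$. With the plus sign, every $L^2$ solution scatters. With the minus sign, every axially symmetric $L^2$ solution scatters. Neither case has a mass threshold.

Non-elliptic Schr\"odinger equations arise for water waves and in optics. Their Cauchy theory goes back to Ghidaglia and Saut \cite{GS}; see \cite{SW} for a survey. The Strichartz estimates are the same as for $e^{it\Delta}$. They give local well-posedness, global existence for powers below $4/d$, and scattering for small data at the power $4/d$. There are no localized traveling waves \cite{GS2}, and it has been an open question whether large solutions exist globally once the power reaches $4/d$. The conserved energy
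$$\int\tfrac12|\nabla_yu|^2-\tfrac12|\nabla_zu|^2+\tfrac1q|u|^q\,dx$$
controls no norm, and the symmetry group contains the noncompact group $O(k,l)$.

The closest earlier results are in two dimensions. Rogers and Vargas \cite{RV} proved a refined Strichartz inequality and deduced concentration of mass at blowup. Dodson, Marzuola, Pausader, and Spirn \cite{DMPS} proved a profile decomposition. Large-data scattering is known for the defocusing Davey--Stewartson II equation, by complete integrability \cite{NRT}. To our knowledge, Theorem~\ref{thm:main} is the first global result for arbitrary $L^2$ data for a non-elliptic equation with the critical power nonlinearity.

The elliptic counterpart $l=0$ is Dodson's theorem \cite{Dod}; see also \cite{Wang} for a recent alternative approach to the elliptic mass-critical problem. Dodson's proof uses positivity of the energy and of the $d$-dimensional interaction Morawetz inequality. It also uses the profile decomposition of \cite{BV}, which rests on bilinear restriction estimates for the elliptic paraboloid. None of these applies to \eqref{nls}.

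\subsection{Outline of the proof of Theorem~\ref{thm:main}}
The local theory uses only Strichartz estimates, so its proofs do not depend on the signature; see \cite{CW, GS} and \cite[Section~3]{TVZ}.

\begin{theorem}[Local well-posedness]\label{thm:lwp}
Each $u_0\in L^2$ gives rise to a unique maximal solution, and its mass is conserved. If its scattering size is finite, it is global and scatters. For small mass, $S_\R(u)\lesssim M(u)^{q/2}$. For each $\phi\in L^2$ there are solutions near $t=\pm\infty$ with $U(-t)u(t)\to\phi$.
\end{theorem}

\begin{theorem}[Stability]\label{thm:stab}
For all $L,\eps>0$ there is $\delta>0$ with the following property. Let $v\in C_tL_x^2(I\times\R^d)$, $t_0\in I$, and $f\in L^2$ satisfy $S_I(v)\leq L$ and
$$\norm{(i\partial_t+\Box)v-F(v)}_{L^{q'}_{t,x}(I)}+\norm{U(t-t_0)(f-v(t_0))}_{L^q_{t,x}(I)}\leq\delta.$$
Then the solution with $u(t_0)=f$ exists on $I$, and $S_I(u-v)\leq\eps$. If also $\norm{f-v(t_0)}_2\leq\delta$, then $\norm{u-v}_{L_t^\infty L_x^2}\leq\eps$.
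\end{theorem}

Let $\eta=\operatorname{diag}(I_k,-I_l)$ and $Q(\xi)=\xi\cdot\eta\xi$. The group $O(k,l)$ consists of the matrices with $\Lambda^T\eta\Lambda=\eta$. If Theorem~\ref{thm:main} fails, we find a counterexample whose orbit is compact modulo all the symmetries, including this group.

\begin{definition}[Almost periodic solutions]\label{def:ap}
A solution $u$ on $I$ is \emph{almost periodic} if $I=\bigcup_{n\in\Z}J_n$, where $J_n=[t_n,t_{n+1}]$ and $S_{J_n}(u)=1$, and the following holds. There are $\xi_n\in\R^d$, matrices $A_n=\lambda_n\Lambda_n$ with $\lambda_n>0$ and $\Lambda_n\in O(k,l)$, and affine paths $x_n(t)$ of velocity $2\eta\xi_n$, such that
\begin{equation}\label{ap1}
u(t,x)=\lambda_n^{-d/2}e^{ix\cdot\xi_n}f_{n,t}\big(A_n^{-1}(x-x_n(t))\big)\quad\text{for }t\in J_n.
\end{equation}
The functions $f_{n,t}$ lie in one compact subset of $L^2$, and uniformly in $n$,
\begin{equation}\label{ap2}
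|J_n|\sim\lambda_n^2,\qquad \norm{A_n^{-1}A_{n+1}}+\norm{A_{n+1}^{-1}A_n}+|A_n^T(\xi_{n+1}-\xi_n)|\lesssim1.
\end{equation}
\end{definition}

The matrices $\Lambda_n$ may grow exponentially. We show that there is nevertheless a direction, with $Q>0$, that they distort only subexponentially.

\begin{theorem}[Reduction to almost periodic solutions]\label{thm:red}
If Theorem~\ref{thm:main} fails, then there are an almost periodic solution and a number $\alpha\geq0$ such that
\begin{equation}\label{rates}
\lambda_n=e^{\alpha n+o(|n|)}\quad\text{and}\quad|\Lambda_n^Te_1|=e^{o(|n|)}\qquad\text{as }n\to\pm\infty.
\end{equation}
\end{theorem}

In the variable $x_1$ the equation is defocusing. On $J_n$, the width, frequency scale, and frequency center of $u$ in this variable are
\begin{equation}\label{wN}
w_n:=|A_n^Te_1|,\qquad N_n:=|A_n^{-1}e_1|=\lambda_n^{-2}w_n,\qquad v_n:=\xi_n\cdot e_1.
\end{equation}
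The identity for $N_n$ follows from $\Lambda^{-1}=\eta\Lambda^T\eta$.

To exclude these solutions we adapt the scheme of Murphy \cite{Mur} for regularities below $1/2$. One first identifies the quantity that the available Morawetz inequality would control, which here is $K=\sum N_n$. One then proves a \emph{long-time Strichartz estimate}, in the sense of Dodson \cite{Dod}, adapted to that quantity. In the \emph{rapid frequency-cascade} scenario, here $\alpha>0$, this estimate gives additional regularity. In the \emph{quasi-soliton} scenario, here $\alpha=0$, it allows one to remove the high frequencies from the Morawetz inequality. Frequency localization of Morawetz inequalities originates in \cite{CKSTT}.

We carry out this scheme in the variable $x_1$ alone, which makes the estimates uniform in $\Lambda_n$. The underlying Morawetz inequality is the one-directional interaction inequality of Planchon and Vega \cite{PV}; see also \cite{CGT}. In \cite{Dod, Mur} cascades are excluded by conservation of energy. We use instead the convexity of $t\mapsto\norm{x_1u(t)}_2$.

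Section~\ref{sec:not} collects notation and standard estimates. Section~\ref{sec:inv} proves the inverse Strichartz theorem, without restriction estimates, and Section~\ref{sec:red} proves Theorem~\ref{thm:red}. Section~\ref{sec:rig} excludes the two scenarios, in Theorems~\ref{thm:cascade} and~\ref{thm:soliton}, and so completes the proof.

We do not treat the cubic equation in two dimensions, nor general data when $k\leq l$. In the latter case our argument fails only in Section~\ref{sec:dir}: the Lyapunov subspace of exponent zero need not contain a vector with $Q>0$.

\section{Notation and useful lemmas}\label{sec:not}

\subsection{Some notation}
We write $x=(x_1,x')$, $2^*=\frac{2d}{d-2}$, and $2_*=\frac{2d}{d+2}$. The unit ball of $\R^d$ is $\B$. We set
$$\norm{f}_{X(I)}:=\norm{f}_{L_t^\infty L_x^2(I\times\R^d)}+\norm{f}_{L_t^2L_x^{2^*}(I\times\R^d)}.$$
This norm controls $L^q_{t,x}$. We use the pointwise bounds
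\begin{gather}
|F(a+b)-F(a)|\lesssim(|a|+|b|)^p|b|,\label{F1}\\
|a|\,|F(a+b)-F(a)-F'(a)b|\lesssim(|a|+|b|)^p|b|^2,\label{F2}
\end{gather}
where $F'$ is the real derivative. For \eqref{F2}, use Taylor's formula if $|b|\leq|a|/2$ and the triangle inequality otherwise.

\subsection{Symmetries}
Let $\G$ be the group of transformations
$$(gu)(t,x)=\lambda^{-d/2}e^{i\theta+ix\cdot\xi_0-i(t-t_0)Q(\xi_0)}\,u\big(\Phi_g^{-1}(t,x)\big),$$
where
$$\Phi_g(t,x)=(t_0+\lambda^2t,\ x_0+Ax+2\lambda^2t\eta\xi_0),\qquad A=\lambda\Lambda,\quad\Lambda\in O(k,l).$$
They preserve \eqref{nls}, the linear equation, the mass, and the $L^q_{t,x}$ norm. We let $\G$ act unitarily on $L^2$ by $U(\cdot)gf=g(U(\cdot)f)$. Let $G$ be the subgroup on which $t_0=0$. We write $g_n\to\infty$ if $g_n$ leaves every compact set.

\begin{lemma}[Orthogonality]\label{lem:orth}
If $g_n\to\infty$, then $\norm{w\cdot g_nv}_{L^{q/2}_{t,x}}\to0$ for all $v,w\in L^q_{t,x}$, and $g_nf\rightharpoonup0$ for all $f\in L^2$.
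\end{lemma}

\begin{proof}
By density it suffices to take $v=w=1_D$ for a ball $D\subset\R^{1+d}$. We must then show that $|\det\Phi_{g_n}|^{-1/2}|D\cap\Phi_{g_n}D|\to0$. This quantity is $\lesssim\prod\min(\sigma_i,\sigma_i^{-1})^{1/2}$, where the $\sigma_i$ are the singular values of the linear part. If these stay in a compact subset of $(0,\infty)$, then the translation part diverges and the intersection is eventually empty. Finally, taking $v=U(\cdot)f$ shows that $U(\cdot)g_nf\to0$ in $L^1_{loc}$, which gives the second claim.
\end{proof}

\subsection{Strichartz and local smoothing estimates}
Up to a unimodular constant, the kernel of $U(t)$ is $(4\pi|t|)^{-d/2}e^{iQ(x)/4t}$. Hence the results of Keel and Tao apply.

\begin{proposition}[Strichartz \cite{KT}]\label{prop:str}
If $(i\partial_t+\Box)f=H_1+H_2+H_3$ on $I\ni t_*$, then
$$\norm{f}_{X(I)}\lesssim\norm{f(t_*)}_2+\norm{H_1}_{L^1_tL^2_x}+\norm{H_2}_{L^{q'}_{t,x}}+\norm{H_3}_{L^2_tL_x^{2_*}}.$$
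The homogeneous estimate also holds in the Lorentz space $L^2_tL_x^{2^*,2}$.
\end{proposition}

\begin{lemma}[Local smoothing]\label{lem:smooth}
Let $c,v\in\R$, and let $P_N$ be a smooth Littlewood--Paley projection to $|\xi_1-v|\sim N$. If $(i\partial_t+\Box)f=H$ on $J$, then
$$\norm{P_Nf(t,c+2vt,x')}_{L^2_{t,x'}(J\times\R^{d-1})}\lesssim N^{-1/2}\big(\norm{P_Nf}_{L_t^\infty L_x^2}+\norm{P_NH}_{L^{q'}_{t,x}}\big).$$
\end{lemma}

\begin{proof}
A Galilean transformation reduces to $c=v=0$. For free solutions, apply Plancherel in $(t,x')$ and change variables from $\xi_1$ to $\xi_1^2$ on each half-line. Combine this with the dual Strichartz estimate. Since $q'<2$, the Christ--Kiselev lemma \cite{CK} gives the inhomogeneous bound.
\end{proof}

\subsection{Local conservation laws}
To a function $\phi$ we associate the following functions of $(t,x_1)$:
$$(\rho,j,\kappa,\sigma):=\int_{\R^{d-1}}\big(|\phi|^2,\ \Im(\bar\phi\,\partial_1\phi),\ |\partial_1\phi|^2,\ |\phi|^q\big)\,dx'.$$
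Suppose $\phi,\partial_1\phi\in X(I)$ and $(i\partial_t+\Box)\phi=F(\phi)+H$, with $H,\partial_1H\in L^{q'}_{t,x}+L^1_tL^2_x$. Then, in the sense of distributions,
\begin{align}
\partial_t\rho+2\partial_1j&=2\int\Im(\bar\phi H)\,dx',\label{mass}\\
\partial_tj+\partial_1\big(2\kappa-\tfrac12\partial_1^2\rho+\tfrac pq\sigma\big)&=\int\Re(\bar H\partial_1\phi-\bar\phi\,\partial_1H)\,dx'.\label{mom}
\end{align}
To see this, mollify the equation in $x$ and compute. The derivatives in $x'$ disappear after integration, whatever their signs. The remaining terms converge under the stated hypotheses.

\section{An inverse Strichartz theorem}\label{sec:inv}

\begin{theorem}\label{thm:inv}
For each $\eps>0$ there is $c(\eps)>0$ with the following property. If $\norm{f_n}_2\leq1$ and $\norm{U(t)f_n}_{L^q_{t,x}}\geq\eps$, then along a subsequence there are $g_n\in\G$ such that $g_n^{-1}f_n\rightharpoonup\phi$, with $\norm{\phi}_2\geq c(\eps)$.
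\end{theorem}

We need two elementary lemmas. The second is a case of an estimate of Gressman \cite{Gre}.

\begin{lemma}\label{lem:bessel}
Let $f,\varphi_1,\dots,\varphi_m$ have norm at most one. If $\ip{f}{\varphi_i}\geq\delta$ for all $i$ and $|\ip{\varphi_i}{\varphi_{i'}}|\leq\delta^2/2$ for $i\neq i'$, then $m\leq2\delta^{-2}$.
\end{lemma}

\begin{proof}
We have $m^2\delta^2\leq\norm{\sum\varphi_i}^2\leq m+m^2\delta^2/2$.
\end{proof}

\begin{lemma}\label{lem:det}
If $0\leq r\leq1$ and $\int_{\R^d}r\leq1$, then
$$\int_{|\det(b_1,\dots,b_d)|\leq\theta}\ \prod_{i=1}^dr(b_i)\,db_i\leq2^dd!\,\theta.$$
\end{lemma}

\begin{proof}
At the cost of a factor $d!$, assume for each $i$ that $b_i$ is the farthest of $b_i,\dots,b_d$ from the span of $b_1,\dots,b_{i-1}$. Call this distance $s_i$. Fix $b_1,\dots,b_{d-1}$. In the associated Gram--Schmidt basis, the coordinates of $b_d$ are bounded by $s_1,\dots,s_{d-1}$ and $\theta/(s_1\cdots s_{d-1})$. Thus $b_d$ lies in a box of volume $2^d\theta$.
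\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inv}]
Fix $f=f_n$ and put $u(t)=U(t)f$. Implicit constants depend only on $d$ and $\eps$.

\emph{Step 1: one scale and one time interval.} For $j\in\Z$ let
$$E_{j,t}=\{x:2^j\leq|u(t,x)|<2^{j+1}\},\qquad m_j(t)=4^j|E_{j,t}|\leq1,\qquad\tau_j=2^{-pj}.$$
The hypothesis and the Lorentz estimate in Proposition~\ref{prop:str} give, respectively,
$$\sum_j\tau_j^{-1}\int m_j\,dt\gtrsim1,\qquad\sum_j\tau_j^{-1}\int m_j^{1-2/d}\,dt\lesssim1.$$
So for some $\delta\gtrsim1$, the sets $\Theta_j=\{t:m_j(t)\geq\delta\}$ satisfy $\sum_j|\Theta_j|/\tau_j\gtrsim1$. We keep only finitely many $j$, enough to preserve this bound.

For $t\in\Theta_j$ put $\varphi_{j,t}=U(-t)[1_{E_{j,t}}u(t)]$. Then $\ip{f}{\varphi_{j,t}}\geq\delta$. Since $\norm{1_{E_{j,t}}u(t)}_1\leq2\tau_j^{d/4}$, the dispersive estimate gives
$$|\ip{\varphi_{j,t}}{\varphi_{j',t'}}|\leq\delta^2/2\qquad\text{if }|t-t'|>C\sqrt{\tau_j\tau_{j'}}.$$
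Call two such pairs \emph{distant}. Select pairs $(j_i,t_i)$ one at a time, always taking the smallest $\tau_j$ among the pairs distant from all those already selected. By Lemma~\ref{lem:bessel}, this stops after $O(1)$ steps. By construction, $\Theta_j$ is covered by the sets
$$\Theta_{j,i}=\Theta_j\cap\{|t-t_i|\leq C\sqrt{\tau_j\tau_{j_i}}\}\qquad\text{with }\tau_{j_i}\leq\tau_j.$$
Now $|\Theta_{j,i}|/\tau_j\lesssim(\tau_{j_i}/\tau_j)^{1/2}$, which decays geometrically. Hence $|\Theta_{j,i}|\gtrsim\tau_j$ for some $(j,i)$.

After rescaling and translating in time, we have a set $\Theta\subset[-C,C]$ with $|\Theta|\gtrsim1$ such that
\begin{equation}\label{Et}
E_t:=\{1\leq|u(t)|<2\}\quad\text{satisfies}\quad\delta\leq|E_t|\leq1\qquad(t\in\Theta).
\end{equation}

\emph{Step 2: concentration on an ellipsoid.} We claim that every $\Theta'\subset\Theta$ with $|\Theta'|\geq|\Theta|/2$ contains a time $s$ such that
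\begin{equation}\label{ell}
\int_{x_s+B_s\B}|u(s)|^2\,dx\geq\delta_1,\qquad|\det B_s|\sim1,
\end{equation}
for some point $x_s$ and matrix $B_s$. The constants, including $\delta_1\gtrsim1$, do not depend on $\Theta'$.

Define
$$\Pi_t=U(-t)1_{E_t}U(t),\qquad r_t(h)=|E_t\cap(E_t+h)|,$$
and
$$\mu_t(h)=\Big|\int_{E_t}e^{ix\cdot\eta h/2}\,dx\Big|^2=\int r_t(b)e^{ib\cdot\eta h/2}\,db.$$
Then $0\leq r_t,\mu_t\leq1$, $\int r_t\leq1$, and $\int\mu_t\lesssim1$. The kernel of $1_{E_t}U(t-s)1_{E_s}U(s-t)1_{E_t}$ at $(x,\tilde x)\in E_t\times E_t$ has modulus $(4\pi|t-s|)^{-d}\mu_s\big(\frac{x-\tilde x}{t-s}\big)^{1/2}$. Taking the Hilbert--Schmidt norm gives
\begin{equation}\label{HS}
|\ip{\Pi_tf}{\Pi_sf}|^4\leq\norm{\Pi_t\Pi_s\Pi_t}^2\lesssim|t-s|^{-2d}\int r_t(h)\,\mu_s\big(\tfrac h{t-s}\big)\,dh.
\end{equation}

By \eqref{Et} we have $\ip{\Pi_tf}{f}\geq\delta$, so $\norm{\int_{\Theta'}\Pi_tf\,dt}_2^2\gtrsim1$. Expand the square and discard $|t-s|<c$, where $c\gtrsim1$ is small. Then \eqref{HS} and H\"older's inequality give, with all times in $\Theta'$,
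$$\iint r_t(h)\int_{|s-t|\geq c}\mu_s\big(\tfrac h{t-s}\big)\,ds\,dh\,dt\gtrsim1.$$
Apply Cauchy--Schwarz with respect to $r_t(h)\,dh\,dt$, and discard the pairs $(s,s')$ for which $|s-s'|$ is small. Using $r_t\leq1$, we obtain $s,s'\in\Theta'$ with $|s-s'|\gtrsim1$ and
$$\int_{|t|\leq C,\ |t-s|,|t-s'|\geq c}\int\mu_s\big(\tfrac h{t-s}\big)\mu_{s'}\big(\tfrac h{t-s'}\big)\,dh\,dt\gtrsim1.$$
Substitute $h=(t-s)\zeta$ and $\nu=\frac{t-s}{t-s'}$. Since $|\nu|\lesssim1$ and $|d\nu/dt|\gtrsim1$, we get
$$1\lesssim\iint\mu_s(\zeta)\mu_{s'}(\nu\zeta)e^{-\nu^2}\,d\nu\,d\zeta=\sqrt\pi\iint\mu_s(\zeta)r_{s'}(b)e^{-(b\cdot\eta\zeta)^2/16}\,db\,d\zeta.$$
Next apply H\"older's inequality with exponent $d$ with respect to $\mu_s\,d\zeta$. Writing $B$ for the matrix with columns $b_1,\dots,b_d$, we find
$$\int\mathcal I(B)\prod_{i=1}^dr_{s'}(b_i)\,db_i\gtrsim1,\qquad\mathcal I(B):=\int\mu_s(\zeta)e^{-|B^T\eta\zeta|^2/16}\,d\zeta\lesssim1.$$
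By Lemma~\ref{lem:det}, there is $B$ with $|\det B|\gtrsim1$ and $\mathcal I(B)\gtrsim1$. Evaluating the Gaussian integral gives
$$\mathcal I(B)=\frac{(16\pi)^{d/2}}{|\det B|}\iint_{E_s\times E_s}e^{-|B^{-1}(x-\tilde x)|^2}\,dx\,d\tilde x.$$
Hence $|\det B|\sim1$, and $|E_s\cap(x_s+RB\B)|\gtrsim1$ for some $x_s$ and some $R\sim1$. Since $|u(s)|\geq1$ on $E_s$, this proves \eqref{ell}.

\emph{Step 3: the shape of the ellipsoid.} Let $m$ be a large integer depending on $\delta_1$. Applying Step 2 repeatedly, we find times $s_1,\dots,s_m$ that satisfy \eqref{ell} and are separated by $|\Theta|/4m$. From now on, $\Pi_i$ is the projection defined as above from the time $s_i$ and the ellipsoid $x_i+B_i\B$. Join $i$ and $i'$ by an edge if $|\ip{\Pi_if}{\Pi_{i'}f}|>\delta_1^2/2$. By Lemma~\ref{lem:bessel}, independent sets in this graph have at most $2\delta_1^{-2}$ elements. By Ramsey's theorem, the graph contains a triangle, say $\{1,2,3\}$.

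The bound \eqref{HS} holds for any sets of finite measure. For an edge $\{i,i'\}$ it gives
$$1\lesssim\int_{|h|\leq2}\Big|\widehat{1_\B}\Big(\frac{M_{i'i}h}{2(s_i-s_{i'})}\Big)\Big|^2\,dh,\qquad M_{i'i}:=B_{i'}^T\eta B_i.$$
Since $\widehat{1_\B}$ vanishes at infinity, $\norm{M_{i'i}}\lesssim1$. Since $|\det M_{i'i}|\sim1$, the inverse is bounded too. It follows that
$$M_{11}=M_{12}M_{32}^{-1}M_{31}$$
and its inverse are bounded. This matrix is symmetric with signature $(k,l)$. By the spectral theorem, $M_{11}=C_1^T\eta C_1$ with $C_1$ and $C_1^{-1}$ bounded. Then $\Lambda:=B_1C_1^{-1}$ belongs to $O(k,l)$, and the matrices
$$\Lambda^{-1}B_1=C_1,\qquad\Lambda^{-1}B_2=\eta C_1^{-T}M_{12}$$
are bounded.

\emph{Step 4: passage to the limit.} Apply $\Lambda^{-1}$. Then use a translation and a Galilean transformation to move the centers of the first two ellipsoids to the origin. Altogether we have found $g_n\in\G$ with
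$$|\ip{T_ng_n^{-1}f_n}{g_n^{-1}f_n}|\geq\delta_1^2/2,\qquad T_n=U(-s_2)1_{C_2\B}U(s_2-s_1)1_{C_1\B}U(s_1).$$
The parameters $s_i$ and $C_i$ depend on $n$, but they are bounded and $|s_1-s_2|\gtrsim1$. Along a subsequence, $T_n$ therefore converges in norm to a compact operator of norm at most one. Any weak limit $\phi$ of $g_n^{-1}f_n$ along this subsequence satisfies $\norm{\phi}_2^2\geq\delta_1^2/2$.
\end{proof}

In case (b) of Theorem~\ref{thm:main} we have $l\geq2$. Let $\G_{\rm rad}\subset\G$ be the subgroup on which $\Lambda=I$ and $x_0,\xi_0\in\R^k\times\{0\}$. It preserves radiality in $z$.

\begin{lemma}\label{lem:rad}
If $l\geq2$ and the $f_n$ are radial in $z$, then in Theorem~\ref{thm:inv} we may take $g_n\in\G_{\rm rad}$.
\end{lemma}

\begin{proof}
Let $O\in SO(l)$ act on $z$, and let $dO$ be normalized Haar measure. We have $\ip{f_n}{\int Og_n\phi\,dO}\to\norm{\phi}_2^2$, and so
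$$\int\ip{g_n^{-1}Og_n\phi}{\phi}\,dO=\Big\|\int Og_n\phi\,dO\Big\|_2^2\gtrsim1.$$
By Lemma~\ref{lem:orth}, the affine maps $\Phi_{g_n}^{-1}O\Phi_{g_n}$ are uniformly bounded on sets of $O$ of measure $\gtrsim1$. As functions of $O$, their coefficients lie in a fixed finite-dimensional space of analytic functions on the connected group $SO(l)$. No nonzero element of this space vanishes on a set of positive measure. By compactness of its unit sphere, the maps are uniformly bounded on all of $SO(l)$.

Averaging in $O$ shows that $\Phi_{g_n}^{-1}\pi\Phi_{g_n}$ is bounded, where $\pi(t,y,z)=(t,y,0)$. With $\pi_z=(I-\eta)/2$, we have
$$\Phi_g^{-1}\pi\Phi_g(t,x)=\big(t,\ x-A^{-1}\pi_z(x_0+Ax+2\lambda^2t\eta\xi_0)\big).$$
Thus $\Lambda^{-1}\eta\Lambda=\eta\Lambda^T\Lambda$ is bounded along the sequence. Hence so are $\Lambda$, $\lambda^{-1}\pi_zx_0$, and $\lambda\pi_z\xi_0$. We can therefore write $g_n=g_n'g_n''$, where $g_n'\in\G_{\rm rad}$ and $g_n''$ converges along a subsequence. Replace $g_n$ by $g_n'$.
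\end{proof}

\section{Reduction to almost periodic solutions}\label{sec:red}

In this section we prove Theorem~\ref{thm:red}. In case (b), all functions are taken radial in $z$, and $\G$ and $G$ are replaced by $\G_{\rm rad}$ and $G\cap\G_{\rm rad}$.

\subsection{Minimal counterexamples}
Let $L(m)$ be the supremum of the scattering sizes of solutions of mass at most $m$. If Theorem~\ref{thm:main} fails, then $M_c:=\sup\{m:L(m)<\infty\}$ is finite and positive. With Section~\ref{sec:inv} available, the argument of \cite{Ker, TVZ} gives the following.

\begin{proposition}[Palais--Smale condition]\label{prop:PS}
Let $u_n$ be solutions with $M(u_n)\to M_c$ whose scattering sizes on $t\geq0$ and on $t\leq0$ both tend to infinity. Then there are $h_n\in G$ such that $h_nu_n(0)$ converges in $L^2$ along a subsequence.
\end{proposition}

\begin{proof}
Apply Theorem~\ref{thm:inv} (and Lemma~\ref{lem:rad} in case (b)) to $u_n(0)$, subtract the profile, and repeat. By Lemma~\ref{lem:orth} and a diagonal argument, we obtain
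$$u_n(0)=\sum_{i\leq J}g_n^i\phi^i+r_n^J,\qquad\lim_{J\to\infty}\limsup_{n\to\infty}\norm{U(t)r_n^J}_{L^q_{t,x}}=0.$$
Here $(g_n^i)^{-1}g_n^{i'}\to\infty$ for $i\neq i'$, and $\sum_{i\leq J}M(\phi^i)+M(r_n^J)\to M_c$. Let $s_n^i=-t_0/\lambda^2$, computed from the parameters of $g_n^i$. We may assume that $s_n^i\to s^i\in[-\infty,\infty]$. Let $v^i$ be the maximal solution with $\norm{v^i(s)-U(s)\phi^i}_2\to0$ as $s\to s^i$.

Suppose that $\sup_iM(\phi^i)<M_c$. Then each $v^i$ is global, and $S_\R(v^i)\lesssim M(\phi^i)$ uniformly in $i$. Put $u_n^J=\sum_{i\leq J}g_n^iv^i$. Lemma~\ref{lem:orth} gives $\limsup_nS_\R(u_n^J)\lesssim1$, uniformly in $J$, and
$$\Big\|F(u_n^J)-\sum_{i\leq J}F(g_n^iv^i)\Big\|_{L^{q'}_{t,x}}\to0.$$
Also $u_n(0)-u_n^J(0)-r_n^J\to0$ in $L^2$. For large $J$, Theorem~\ref{thm:stab} now bounds the scattering size of $u_n$, a contradiction.

Thus there is a single profile, and $u_n(0)-g_n^1\phi^1\to0$ in $L^2$. If $s^1=\pm\infty$, the free evolution of $u_n(0)$ tends to zero in $L^q_{t,x}$ on $\pm t\geq0$. This again contradicts Theorem~\ref{thm:stab}. So $s^1$ is finite, and the conclusion follows because $g_n^1\phi^1\in G\,U(s_n^1)\phi^1$.
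\end{proof}

Let $\mathcal C$ be the set of data of mass $M_c$ whose maximal solutions have infinite scattering size in both time directions. It is invariant under $G$ and under the flow. By Theorem~\ref{thm:stab} it is closed. To see that it is nonempty, take solutions with mass tending to $M_c$ and scattering size tending to infinity, and translate time to split the scattering size evenly. Then apply Proposition~\ref{prop:PS} and Theorem~\ref{thm:stab}.

By Proposition~\ref{prop:PS}, there are finitely many $\chi_i\in\mathcal C$ such that every $G$-orbit in $\mathcal C$ meets
$$\mathcal K:=\{f\in\mathcal C:\max_i|\ip{f}{\chi_i}|\geq M_c/2\}.$$
This set is compact. Indeed, any sequence in $\mathcal K$ has a subsequence $h_nf_n$ with $f_n$ convergent, and Lemma~\ref{lem:orth} shows that $h_n$ is bounded.

\subsection{The choice of direction}\label{sec:dir}
For $f\in\mathcal C$ with solution $u$, define $\tau(f)>0$ by $S_{[0,\tau(f)]}(u)=1$, and set $\mathsf Tf=u(\tau(f))$. The maps $\tau$ and $\mathsf T$ are continuous by Theorem~\ref{thm:stab}. Let
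$$\Omega:=\big\{(f_n,g_n)_{n\in\Z}\in(\mathcal K\times G)^\Z:\ \mathsf Tf_n=g_nf_{n+1}\text{ for all }n\big\}.$$
By Lemma~\ref{lem:orth}, the set $\{g\in G:g\mathcal K\cap\mathsf T\mathcal K\neq\emptyset\}$ is compact. Hence $\Omega$ is compact and metrizable. It is nonempty by compactness, since any $f\in\mathcal K$ starts an infinite forward sequence. The shift is a homeomorphism of $\Omega$, so it has an ergodic invariant probability measure.

Each point of $\Omega$ gives an almost periodic solution. Let $u_n$ be the maximal solution with data $f_n$. Let $\tilde g_n\in\G$ have the parameters of $g_n$, except that $t_0=\tau(f_n)$. By uniqueness, $u_n=\tilde g_nu_{n+1}$. Define $h_0=1$ and $h_{n+1}=h_n\tilde g_n$ for $n\in\Z$. Then $u:=h_nu_n$ does not depend on $n$. Let $t_n,\xi_n,A_n=\lambda_n\Lambda_n$ be the parameters of $h_n$, and let primes denote those of $g_n$. The group law gives
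$$t_{n+1}=t_n+\lambda_n^2\tau(f_n),\qquad A_{n+1}=A_nA_n',\qquad\xi_{n+1}=\xi_n+A_n^{-T}\xi_n'.$$
This proves \eqref{ap2}. Formula \eqref{ap1} holds because the functions $u_n(s)$, $0\leq s\leq\tau(f_n)$, form a precompact set.

Now choose a point of $\Omega$ that is typical for the ergodic measure. Birkhoff's theorem gives $\log\lambda_n=\alpha n+o(|n|)$ for some $\alpha\in\R$. In case (b) we have $\Lambda_n=I$, so \eqref{rates} holds.

In case (a), apply the two-sided multiplicative ergodic theorem \cite{Ose} to the cocycle $\Lambda_n^T$, whose generator is continuous. It gives a splitting $\R^d=\bigoplus_\beta V_\beta$ such that
$$\lim_{n\to\pm\infty}\tfrac1n\log|\Lambda_n^Te|=\beta\qquad\text{for }e\in V_\beta\setminus\{0\}.$$
For $e\in V_\beta$ and $e'\in V_{\beta'}$ we have $e\cdot\eta e'=\Lambda_n^Te\cdot\eta\Lambda_n^Te'$. If $\beta+\beta'\neq0$, the right side tends to zero in one time direction. Thus $Q$ vanishes on $V_+=\bigoplus_{\beta>0}V_\beta$ and on $V_-=\bigoplus_{\beta<0}V_\beta$, and both spaces are $Q$-orthogonal to $V_0$.

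It follows that $Q$ is nondegenerate on $V_+\oplus V_-$, with signature $(r,r)$ for some $r\leq l$. So $Q$ has signature $(k-r,l-r)$ on $V_0$. Since $k>l$, there is $e\in V_0$ with $Q(e)=1$. Choose $\Lambda\in O(k,l)$ with $\Lambda^Te_1=e$, and apply this symmetry to $u$. It replaces $\Lambda_n$ by $\Lambda\Lambda_n$, and \eqref{rates} follows.

In either case, replacing $u$ by $\bar u(-t)$ if necessary gives $\alpha\geq0$. This proves Theorem~\ref{thm:red}.\qed

\section{Exclusion of almost periodic solutions}\label{sec:rig}

In this section $u$ is an almost periodic solution, and implicit constants may depend on $u$. By Proposition~\ref{prop:str}, \eqref{ap2}, and \eqref{wN},
$$\norm{u}_{X(J_n)}\lesssim1,\qquad|v_{n+1}-v_n|\lesssim N_n.$$
Let $v(t)$ be the continuous function that is affine on each $J_n$ and satisfies $v(t_n)=v_n$. For $h\in\R$ we define
$$u^h(t,x):=e^{-ihv(t)}u(t,x+he_1).$$
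It solves
\begin{equation}\label{uh}
(i\partial_t+\Box)u^h=F(u^h)+h\dot v\,u^h.
\end{equation}
In \eqref{ap1}, passing from $u$ to $u^h$ translates $f_{n,t}$ by a vector of length $|h|N_n$ and changes its phase by $O(|h|N_n)$. By compactness, there is a nondecreasing function $\omega$ with $\omega(0+)=0$ such that
\begin{equation}\label{modulus}
\norm{u^h(t)-u(t)}_2\leq\omega(|h|N_n)\qquad(t\in J_n).
\end{equation}
For $a\leq b$ we write
$$I_{a,b}:=J_a\cup\dots\cup J_b,\qquad K_{a,b}:=\sum_{n=a}^bN_n.$$
Note that $\int_{I_{a,b}}|\dot v|\,dt\lesssim K_{a,b}$. Finally, let $\mathcal E_n^R(t):=x_n(t)+RA_n\B$. This ellipsoid has volume $\sim R^d\lambda_n^d$. It lies in a slab normal to $e_1$ that has width $2Rw_n$ and moves with velocity $2v_n$.

\subsection{Long-time Strichartz estimates}

\begin{proposition}[Long-time Strichartz estimate]\label{prop:LTS}
For all $a\leq b$, $t_*\in I_{a,b}$, and $h\in\R$,
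$$\norm{u^h-u}_{X(I_{a,b})}\lesssim\norm{u^h(t_*)-u(t_*)}_2+|h|K_{a,b}.$$
\end{proposition}

The proof sums the following estimate over the intervals $J_n$.

\begin{lemma}\label{lem:rec}
For each $\eps>0$, with all norms taken over $J_n\times\R^d$,
$$\norm{F(u^h)-F(u)}_{L^2_tL_x^{2_*}}^2\leq\eps\norm{u^h-u}_{L^2_tL_x^{2^*}}^2+C_\eps|h|N_n\big(\norm{u^h-u}_{X}+|h|N_n\big).$$
\end{lemma}

\begin{proof}
The function $\tilde u=e^{-ihv_n}u(t,x+he_1)$ solves \eqref{nls}. On $J_n$ it differs from $u^h$ by a phase of size $O(|h|N_n)$. Therefore
$$\norm{u^h-\tilde u}_X+\norm{F(u^h)-F(\tilde u)}_{L^2_tL_x^{2_*}}\lesssim|h|N_n.$$
With $f=\tilde u-u$, it suffices to prove that for each $\eps>0$,
\begin{equation}\label{rec1}
\norm{(|u|^p+|\tilde u|^p)f}_{L^2_tL_x^{2_*}}^2\leq\eps\norm{f}^2_{L^2_tL_x^{2^*}}+C_\eps|h|N_n\norm{f}_X.
\end{equation}

We first bound the trace of $f$ on a moving hyperplane. Let $P_N$ be as in Lemma~\ref{lem:smooth} with $v=v_n$, and put $H=(i\partial_t+\Box)f=F(\tilde u)-F(u)$. By \eqref{F1} we have $\norm{H}_{L^{q'}_{t,x}}\lesssim\norm{f}_X$. On the other hand, $f$ and $H$ are obtained from $u$ and $F(u)$ by the Fourier multiplier $e^{ih(\xi_1-v_n)}-1$. Its composition with $P_N$ is convolution in $x_1$ with a kernel of $L^1$ norm $O(|h|N)$. Hence
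$$\norm{P_Nf}_{L_t^\infty L_x^2}+\norm{P_NH}_{L^{q'}_{t,x}}\lesssim\min(\norm{f}_X,|h|N).$$
Lemma~\ref{lem:smooth} now gives, uniformly in $c$,
\begin{equation}\label{trace}
\norm{f(t,c+2v_nt,x')}_{L^2_{t,x'}}\lesssim\sum_{N\in2^\Z}N^{-1/2}\min(\norm{f}_X,|h|N)\lesssim\big(|h|\,\norm{f}_X\big)^{1/2}.
\end{equation}

Let $\delta>0$. By compactness there is $R$, independent of $n$ and $t$, such that
$$|u(t)|\leq R\lambda_n^{-d/2}1_{\mathcal E_n^R(t)}+r(t),\qquad r\geq 0,\quad\norm{r(t)}_2\leq\delta.$$
By H\"older's inequality,
$$\norm{|u|^pf}_{L_x^{2_*}}\lesssim\delta^p\norm{f}_{L_x^{2^*}}+C_R\lambda_n^{-1}\norm{f}_{L^2(\mathcal E_n^R(t))}.$$
Integrating the square of \eqref{trace} in $c$ across the slab, we find
$$\lambda_n^{-2}\int_{J_n}\norm{f}_{L^2(\mathcal E_n^R(t))}^2\,dt\lesssim R\lambda_n^{-2}w_n|h|\,\norm{f}_X=R|h|N_n\norm{f}_X.$$
The same argument applies to $|\tilde u|^pf$, with the slab translated by $-he_1$. Taking $\delta$ small proves \eqref{rec1}.
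\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:LTS}]
Write $K=K_{a,b}$ and $\beta=\norm{u^h-u}_{X(I_{a,b})}$, which is finite. Apply Proposition~\ref{prop:str} to $u^h-u$, placing the last term of \eqref{uh} in $L^1_tL^2_x$. Summing Lemma~\ref{lem:rec} over $n$ gives
$$\beta^2\lesssim\norm{u^h(t_*)-u(t_*)}_2^2+\eps\beta^2+C_\eps\big(|h|K\beta+h^2K^2\big).$$
Choose $\eps$ small and apply Young's inequality.
\end{proof}

\subsection{The rapid frequency-cascade scenario}

\begin{theorem}[No frequency-cascades]\label{thm:cascade}
No almost periodic solution satisfies \eqref{rates} with $\alpha>0$.
\end{theorem}

\begin{proof}
Suppose $u$ does. By \eqref{ap2} and \eqref{wN}, as $n\to\pm\infty$,
\begin{equation}\label{casc}
w_n=e^{\alpha n+o(|n|)},\quad K_n:=\sum_{m\geq n}N_m=e^{-\alpha n+o(|n|)},\quad|J_n|=e^{2\alpha n+o(|n|)}.
\end{equation}
In particular $v_n$ converges as $n\to\infty$. Galilean transformations preserve Definition~\ref{def:ap} and the matrices $A_n$, so we may take the limit to be zero. Then $|v(t)|\lesssim K_n$ on $J_n$.

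\emph{Additional regularity.} Apply Proposition~\ref{prop:LTS} on $I_{n,b}$ with $t_*=t_b$, and let $b\to\infty$. By \eqref{modulus}, the first term on the right tends to zero. Thus $\norm{u^h-u}_{X(J_n)}\lesssim|h|K_n$. Dividing by $|h|$ and letting $h\to0$, we obtain
\begin{equation}\label{reg}
\norm{\partial_1u}_{X(J_n)}\lesssim K_n.
\end{equation}
Hence \eqref{mass} and \eqref{mom} hold for $u$, with $H=0$. The momentum $\int j\,dx_1$ is conserved. It vanishes because $K_n\to0$ as $n\to\infty$.

\emph{Finite variance.} Define
$$W_R(t)^2=\iint\min(|a-b|,R)^2\rho(t,a)\rho(t,b)\,da\,db.$$
By \eqref{mass} and $j^2\leq\rho\kappa$, we have $|W_R'|\lesssim\norm{\partial_1u}_2$, uniformly in $R$. As $n\to-\infty$ we have $w_n\to0$, so \eqref{ap1} gives $W_R(t_n)\to0$. Integrate in time and let $R\to\infty$. By \eqref{casc} and \eqref{reg},
$$W_\infty(t)\lesssim\sum_{m\leq n}|J_m|K_m<\infty\qquad(t\in J_n).$$
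The right side tends to zero as $n\to-\infty$. Thus $x_1u(t)\in L^2$. Since the momentum vanishes, $\int x_1\rho\,dx_1$ is constant, and after a translation it is zero. Then $W(t):=\norm{x_1u(t)}_2$ is a constant multiple of $W_\infty(t)$, so
\begin{equation}\label{W0}
W(t)\to0\qquad\text{as }t\to\inf I.
\end{equation}

\emph{Convexity.} Test \eqref{mass} and \eqref{mom} against truncations of $x_1^2$ and $x_1$. This gives
$$(W^2)'=4\int x_1j\,dx_1,\qquad(W^2)''=8\norm{\partial_1u}_2^2+\tfrac{4p}q\norm{u}_q^q.$$
Hence $|W'|\leq2\norm{\partial_1u}_2$ and $WW''=\frac12(W^2)''-(W')^2\geq0$. So $W$ is convex. By \eqref{reg}, $W'\to0$ as $t\to\sup I$, and therefore $W$ is nonincreasing. Since $W>0$, this contradicts \eqref{W0}.
\end{proof}

\subsection{A frequency-localized Morawetz inequality}

\begin{proposition}[Frequency-localized Morawetz]\label{prop:mor}
For all $a\leq b$ we have $K_{a,b}\lesssim N_a+N_b$.
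\end{proposition}

We first bound the main term of the Morawetz identity from below.

\begin{lemma}[Lower bound]\label{lem:lb}
Let $t\in J_n$ and $m=M(u)$. Suppose that $\partial_1\phi\in L^2$ and $\norm{\phi-u(t)}_2\leq\sqrt m/20$. Then the densities of $\phi$ satisfy
$$\int(\rho\kappa-j^2)\,dx_1\gtrsim\lambda_n^{-2}N_n.$$
\end{lemma}

\begin{proof}
By compactness, we can fix $R$, independent of $n$ and $t$, such that $\mathcal E=\mathcal E_n^R(t)$ satisfies $\norm{\phi}_{L^2(\mathcal E)}\geq0.9\sqrt m$ and $\norm{\phi}_{L^2(\mathcal E^c)}\leq0.1\sqrt m$. Put
$$\gamma=\frac m{4Rw_n},\qquad\Psi(x)=\min(\rho(x_1),\gamma)^{1/2}|\phi(x)|.$$
The part of $\mathcal E$ where $\rho<\gamma$ carries mass at most $2Rw_n\gamma=m/2$. Therefore
$$\norm{\Psi}_{L^2(\mathcal E)}\geq0.5\sqrt{\gamma m},\qquad\norm{\Psi}_{L^2(\mathcal E^c)}\leq0.1\sqrt{\gamma m}.$$
For $h=3R/N_n$, the sets $\mathcal E$ and $\mathcal E+he_1$ are disjoint. So
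$$h\norm{\partial_1\Psi}_2\geq\norm{\Psi(\cdot+he_1)-\Psi}_{L^2(\mathcal E)}\geq0.4\sqrt{\gamma m}.$$
This gives $\norm{\partial_1\Psi}_2^2\gtrsim N_n^2/w_n=\lambda_n^{-2}N_n$.

Now let $\kappa_0=\int(\partial_1|\phi|)^2\,dx'$. Cauchy--Schwarz gives $j^2\leq\rho(\kappa-\kappa_0)$ and $(\partial_1\sqrt\rho)^2\leq\kappa_0$. Hence
\[\norm{\partial_1\Psi}_2^2\leq4\int\rho\kappa_0\,dx_1\leq4\int(\rho\kappa-j^2)\,dx_1.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mor}]
All spacetime norms are over $I_{a,b}\times\R^d$. Write $K=K_{a,b}$ and $N=DK$, where $D$ is a large constant depending only on $u$. It suffices to derive a contradiction from
\begin{equation}\label{contra}
\omega\big((N_a+N_b)/N\big)\leq D^{-2},
\end{equation}
since the failure of \eqref{contra} gives $N_a+N_b\gtrsim K$. By a Galilean transformation we may assume that $v(t_a)=0$, so that $|v|\lesssim K$ on $I_{a,b}$. Proposition~\ref{prop:LTS}, \eqref{modulus}, and \eqref{contra} give
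\begin{equation}\label{beta}
\beta:=\sup_{|h|\leq1/N}\norm{u^h-u}_X\lesssim D^{-1}.
\end{equation}

Fix an even, nonnegative $\psi\in C_c^\infty(-1,1)$ with $\int\psi=1$. We suppress the frequencies $|\xi_1-v(t)|\gg N$ by setting
$$\phi:=\int\psi(s)u^{s/N}\,ds.$$
Then $\norm{\phi-u}_X\leq\beta$. Since $\partial_hu^h=(\partial_1-iv)u^h$, we have
\begin{equation}\label{dphi}
(\partial_1-iv)\phi=-N\int\psi'(s)(u^{s/N}-u)\,ds,\qquad\norm{(\partial_1-iv)\phi}_X\lesssim N\beta.
\end{equation}
From now on, $\rho,j,\kappa,\sigma$ are the densities of $\phi$. By \eqref{dphi},
\begin{equation}\label{rhoj}
\norm{\rho(t)}_\infty+\norm{j(t)}_1\lesssim\norm{\phi(t)}_2\norm{\partial_1\phi(t)}_2\lesssim N.
\end{equation}

By \eqref{uh} and the evenness of $\psi$, we have $(i\partial_t+\Box)\phi=F(\phi)+H$, where $H=H_1+H_2$ and
$$H_1=\int\psi(s)\big[F(u^{s/N})-F(\phi)\big]\,ds,\qquad H_2=\frac{\dot v}N\int s\psi(s)(u^{s/N}-u)\,ds.$$
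By \eqref{F1} and H\"older's inequality,
\begin{equation}\label{H}
\norm{H_1}_{L^2_tL_x^{2_*}}\lesssim\beta,\qquad\norm{H_2}_{L^1_tL^2_x}\lesssim K\beta/N.
\end{equation}
The term $H_1$ is in fact quadratic in the differences, as in the commutator estimate of Constantin, E, and Titi \cite{CET}. Indeed, $\int\psi(s)(u^{s/N}-\phi)\,ds=0$, so we may subtract $F'(\phi)(u^{s/N}-\phi)$ inside the bracket. Then \eqref{F2} gives
\begin{equation}\label{quad}
\norm{\phi H_1}_{L^1_{t,x}}\lesssim\norm{u}_{L_t^\infty L_x^2}^p\sup_{|h|\leq1/N}\norm{u^h-\phi}_{L^2_tL_x^{2^*}}^2\lesssim\beta^2.
\end{equation}

Define the Morawetz action
$$\Mor(t):=\iint\sgn(r-r')\,j(t,r)\rho(t,r')\,dr\,dr'.$$
By antisymmetry, it is unchanged if $j$ is replaced by $j-v\rho$. Hence $|\Mor|\lesssim\norm{(\partial_1-iv)\phi}_2$. At the two endpoints of $I_{a,b}$, the identity in \eqref{dphi}, together with \eqref{modulus} and \eqref{contra}, gives
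\begin{equation}\label{bdry}
|\Mor|\lesssim ND^{-2}=K/D.
\end{equation}
Since $\phi$ is smooth in $x_1$, we may differentiate $\Mor$ using \eqref{mass} and \eqref{mom}. We obtain
\begin{equation}\label{morid}
\partial_t\Mor=\int\Big[4(\rho\kappa-j^2)+(\partial_1\rho)^2+\tfrac{2p}q\rho\sigma\Big]\,dx_1+\mathrm{Err},
\end{equation}
where, after an integration by parts,
\begin{align*}
\mathrm{Err}={}&2\int_{\R^d}\big[(\sgn*\rho)\Re(\bar H\partial_1\phi)+\rho\Re(\bar\phi H)\big]\,dx\\
&-2\int_{\R^d}(\sgn*j)\Im(\bar\phi H)\,dx.
\end{align*}
Using $|v|\lesssim N$ and \eqref{beta}--\eqref{quad}, we estimate
$$\int_{I_{a,b}}|\mathrm{Err}|\,dt\lesssim\norm{H(\partial_1-iv)\phi}_{L^1_{t,x}}+N\norm{\phi H}_{L^1_{t,x}}\lesssim N\beta^2+K\beta\lesssim K/D.$$

For large $D$, Lemma~\ref{lem:lb} applies to $\phi(t)$ at every time, by \eqref{beta}. Since $|J_n|\sim\lambda_n^2$, the time integral of the main term in \eqref{morid} is $\gtrsim K$. Integrating \eqref{morid} and using \eqref{bdry}, we find $K\lesssim K/D$. The implicit constant does not depend on $D$, $a$, or $b$. This is a contradiction for large $D$.
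\end{proof}

\subsection{The quasi-soliton scenario}

\begin{theorem}[No quasi-solitons]\label{thm:soliton}
No almost periodic solution satisfies \eqref{rates} with $\alpha=0$.
\end{theorem}

\begin{proof}
Suppose $u$ does. Then $N_n=e^{o(|n|)}$, so $\Sigma_n:=K_{-n,n}$ grows subexponentially. But Proposition~\ref{prop:mor} gives
$$\Sigma_n-\Sigma_{n-1}=N_{-n}+N_n\geq c\,\Sigma_n\geq c\,\Sigma_{n-1}$$
for some $c>0$. Thus $\Sigma_n\geq(1+c)^nN_0$, a contradiction.
\end{proof}

Theorems~\ref{thm:red}, \ref{thm:cascade}, and~\ref{thm:soliton} together prove Theorem~\ref{thm:main}.

\begin{thebibliography}{99}
\bibitem{BV} P. B\'egout and A. Vargas, \emph{Mass concentration phenomena for the $L^2$-critical nonlinear Schr\"odinger equation}, Trans. Amer. Math. Soc. 359 (2007).
\bibitem{CW} T. Cazenave and F. Weissler, \emph{The Cauchy problem for the critical nonlinear Schr\"odinger equation in $H^s$}, Nonlinear Anal. 14 (1990).
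\bibitem{CK} M. Christ and A. Kiselev, \emph{Maximal functions associated to filtrations}, J. Funct. Anal. 179 (2001).
\bibitem{CGT} J. Colliander, M. Grillakis, and N. Tzirakis, \emph{Tensor products and correlation estimates with applications to nonlinear Schr\"odinger equations}, Comm. Pure Appl. Math. 62 (2009).
\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, and T. Tao, \emph{Global well-posedness and scattering for the energy-critical nonlinear Schr\"odinger equation in $\R^3$}, Ann. of Math. 167 (2008).
\bibitem{CET} P. Constantin, W. E, and E. Titi, \emph{Onsager's conjecture on the energy conservation for solutions of Euler's equation}, Comm. Math. Phys. 165 (1994).
\bibitem{Dod} B. Dodson, \emph{Global well-posedness and scattering for the defocusing, $L^2$-critical nonlinear Schr\"odinger equation when $d\geq3$}, J. Amer. Math. Soc. 25 (2012).
\bibitem{DMPS} B. Dodson, J. Marzuola, B. Pausader, and D. Spirn, \emph{The profile decomposition for the hyperbolic Schr\"odinger equation}, Illinois J. Math. 62 (2018).
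\bibitem{GS} J.-M. Ghidaglia and J.-C. Saut, \emph{Nonelliptic Schr\"odinger equations}, J. Nonlinear Sci. 3 (1993).
\bibitem{GS2} J.-M. Ghidaglia and J.-C. Saut, \emph{Nonexistence of travelling wave solutions to nonelliptic nonlinear Schr\"odinger equations}, J. Nonlinear Sci. 6 (1996).
\bibitem{Gre} P. Gressman, \emph{On multilinear determinant functionals}, Proc. Amer. Math. Soc. 139 (2011).
\bibitem{KT} M. Keel and T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998).
\bibitem{Ker} S. Keraani, \emph{On the blow up phenomenon of the critical nonlinear Schr\"odinger equation}, J. Funct. Anal. 235 (2006).
\bibitem{Mur} J. Murphy, \emph{The radial defocusing nonlinear Schr\"odinger equation in three space dimensions}, Comm. Partial Differential Equations 40 (2015).
\bibitem{NRT} A. Nachman, I. Regev, and D. Tataru, \emph{A nonlinear Plancherel theorem with applications to global well-posedness for the defocusing Davey--Stewartson equation and to the inverse boundary value problem of Calder\'on}, Invent. Math. 220 (2020).
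\bibitem{Ose} V. I. Oseledets, \emph{A multiplicative ergodic theorem. Lyapunov characteristic numbers for dynamical systems}, Trans. Moscow Math. Soc. 19 (1968).
\bibitem{PV} F. Planchon and L. Vega, \emph{Bilinear virial identities and applications}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).
\bibitem{RV} K. Rogers and A. Vargas, \emph{A refinement of the Strichartz inequality on the saddle and applications}, J. Funct. Anal. 241 (2006).
\bibitem{SW} J.-C. Saut and Y. Wang, \emph{On the hyperbolic nonlinear Schr\"odinger equations}, Adv. Contin. Discrete Models (2024).
\bibitem{TVZ} T. Tao, M. Visan, and X. Zhang, \emph{Minimal-mass blowup solutions of the mass-critical NLS}, Forum Math. 20 (2008).
\bibitem{Wang} J. Wang, \emph{A new proof of global well-posedness for the mass-critical nonlinear Schr\"odinger equation and its extension to Hamiltonian systems}, preprint, arXiv:2611.41180 (2026).
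\end{thebibliography}

\end{document}
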